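\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\HH}{\mathbf H}
\newcommand{\A}{\mathbf A}
\newcommand{\E}{\mathcal E}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}

\title{Integer points on Markoff--Hurwitz varieties\\ with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q$ be any integer polynomial of degree at most two, and let $a\neq0$ and $n\geq3$. We prove that, away from polynomial curves, the equation
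\[
Q(x_1,\ldots,x_n)=ax_1x_2\cdots x_n
\]
has at most $\exp(C\sqrt{\log R})$ integer solutions of size at most $R$. The same bound holds for every integral model of a relative $\SL_2$ character variety of a surface. Earlier counting theorems need the symmetries of the variety to preserve integrality. Without that assumption the growth can exceed every power of $\log R$, and over $\F_q[t]$ the square root in our bound is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix $n\geq3$, a nonzero integer $a$, and a polynomial $Q\in\Z[x_1,\ldots,x_n]$ of degree at most two. Let $V\subset\C^n$ be the hypersurface
\begin{equation}\label{eq:main}
Q(x_1,\ldots,x_n)=ax_1x_2\cdots x_n .
\end{equation}
Our subject is the size of $V(\Z)\cap B(R)$, where $B(R)=[-R,R]^n$.

The Markoff--Hurwitz equation is the case $Q=x_1^2+\cdots+x_n^2-k$. Zagier \cite{Za} showed that the number of Markoff triples in $B(R)$ is asymptotic to a multiple of $(\log R)^2$. Baragar \cite{Ba} found that for larger $n$ the exponent $2$ is replaced by a number $\beta(n)$ which need not be an integer. The definitive result is the following \cite{GMR}.

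\begin{thm}[Gamburd--Magee--Ronan]\label{thm:GMR}
Let $Q=x_1^2+\cdots+x_n^2-k$ and $a\geq1$. After certain explicit families are removed from $V(\Z)$, either finitely many points remain, or the number remaining in $B(R)$ is asymptotic to $c(\log R)^{\beta(n)}$ with $c>0$.
\end{thm}

These theorems use the moves that exchange the two roots of \eqref{eq:main} in one variable. The moves preserve $V(\Z)$, and a descent reduces the count to finitely many orbits. The same mechanism applies to $ax^2+by^2+cz^2=dxyz+1$ when $a$, $b$ and $c$ divide $d$ \cite{BU}.

For a general $Q$ the moves introduce denominators, and $V(\Z)$ can meet infinitely many orbits. Conjectures of Batyrev--Manin type still predict very few integer points away from polynomial curves; see Harpaz \cite{Ha}, Browning--Wilsch \cite{BW} and Koll\'ar--Li \cite{KL}. To our knowledge, the general upper bounds available until now were positive powers of $R$, even for $n=3$. For instance, the surfaces $(ax+1)(bx+1)+(cy+1)(dy+1)=xyz$ are studied only numerically in \cite{BW}.

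We prove a subpolynomial bound with no condition on the coefficients. An \emph{$\A^1$-curve} is the image of a nonconstant polynomial map from the affine line. Definition \ref{def:E} describes an explicit set $\E\subset V$ of \emph{exceptional} points, each of which lies on an $\A^1$-curve in $V$.

\begin{thm}\label{thm:main}
Let $H\geq3$ bound the absolute values of the coefficients in \eqref{eq:main}. There is $C=C(n)$ such that for all $R\geq H$,
\[
|(V(\Z)-\E)\cap B(R)|\leq\exp\big(C\sqrt{\log H\,\log R}\,\big).
\]
Moreover, for each $\epsilon>0$ there is a Zariski closed set $Z\subset\E$ such that $|(V(\Z)-Z)\cap B(R)|\ll_{V,\epsilon}R^\epsilon$.
\end{thm}

For a cubic surface $U\subset\A^3$, Browning and Wilsch write $N_U^\circ(R)$ for the number of integer points in $B(R)$ that lie on no $\A^1$-curve defined over $\Z$.

\begin{cor}\label{cor:cubic}
Let $U\subset\A^3$ be a smooth surface defined by an integer cubic polynomial whose cubic part is a product of three independent rational linear forms. Then $N_U^\circ(R)\leq\exp(C_U\sqrt{\log R})$ for $R\geq3$.
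\end{cor}

In contrast with Theorem \ref{thm:GMR}, these bounds cannot be replaced by a power of $\log R$ in any dimension. Changing a single coefficient of the Markoff--Hurwitz equation is enough to produce growth strictly between logarithmic and polynomial.

\begin{thm}\label{thm:lower}
Let $m\geq2$ and $k\geq0$ be integers with $k+n-3\in\{0,(m-1)^2\}$, and let $V$ be given by
\begin{equation}\label{eq:example}
x_1^2+\cdots+x_{n-1}^2+mx_n^2+k=x_1\cdots x_n .
\end{equation}
For every nonempty Zariski open $U\subset V$ and all sufficiently large $R$,
\[
\exp\big((\log R)^{1/(3\log\log\log R)}\big)\leq|U\cap\Z^n\cap B(R)|\leq\exp\big(C\sqrt{\log R}\,\big).
\]
\end{thm}

The simplest instance is $x^2+y^2+2z^2=xyz$. Over a polynomial ring the two exponents meet.

\begin{thm}\label{thm:ff}
Let $q\equiv3\bmod4$ be a prime power, and let $N(h)$ count the solutions of $x^2+y^2+tz^2=xyz$ in $\F_q[t]$ with all degrees at most $h$. There are $c,C>0$ such that for large $h$,
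\[
c\sqrt h/\log h\leq\log N(h)\leq C\sqrt h .
\]
\end{thm}

\begin{rem}
For $n=3$ and $k=(m-1)^2$, the surface \eqref{eq:example} is smooth and log K3. The upper bound shows that it has no $\A^1$-curve over $\Z$. Hence the polylogarithmic bound proposed in \cite[Conjecture 1.1]{BW} fails for it. Corollary \ref{cor:cubic} is a replacement for that conjecture in this class of surfaces.
\end{rem}

\begin{rem}
We do not determine the true order of growth over $\Z$, and we obtain no asymptotic formula. By Section \ref{sec:lower}, a bound $\exp(C(\log R)^{1/2-\eta})$ for $x^2+y^2+2z^2=xyz$ would imply that $2^s+1$ has $O(s^{1-2\eta})$ distinct prime factors. As far as we know, this is open for every $\eta>0$.
\end{rem}

The idea of the proof is to descend in spite of the denominators, and to stop halfway. Let $A_j$ be the linear map of $\R^{n-1}$ that replaces the $j$th coordinate by the sum of all coordinates. Up to reordering, these are the maps whose orbits are counted in \cite{GMR}. During a descent, the vector $u$ of logarithmic sizes evolves approximately by the $A_j^{-1}$. The vector $\delta$ of exponents in the denominators evolves by the $A_j$. Every $A_j$ is self-adjoint for the form
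\[
\langle u,\delta\rangle=\sum_{i\neq k}u_i\delta_k ,
\]
so $\langle u,\delta\rangle$ stays $O(\log R)$. By the time $\delta$ has size $\sqrt{\log R}$, all but two coordinates of the solution must have logarithmic height $O(\sqrt{\log R})$. The remaining two lie on a conic.

Several ingredients have precedents. The conjugacy of the $A_j$ with their transposes is behind the comparison of the Arnoux--Rauzy and fully subtractive algorithms in \cite{AS}. Mordell and Schinzel used non-integral moves in the opposite direction, to turn points with denominators into integer points; see \cite{KL}. A similar balance between two places occurs in Yamamoto's lower bounds for regulators of real quadratic fields \cite{Ya}.

\subsection{Simple closed curves and character varieties}

Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $b$ boundary components, where $3g-3+b\geq1$. For $\mathbf k\in\Q^b$, let $X_{\mathbf k}$ be the variety of characters of representations $\pi_1\Sigma\to\SL_2(\C)$ with boundary traces $\mathbf k$. Fix generators $g_1,\ldots,g_r$ of $\pi_1\Sigma$. The traces of the products $g_{i_1}\cdots g_{i_l}$ with $i_1<\cdots<i_l$ embed $X_{\mathbf k}$ in affine space.

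Write $X_{\mathbf k}(D,R)$ for the set of points whose coordinates lie in $D^{-1}\Z\cap[-R,R]$. The integer points of any integral model of $X_{\mathbf k}$ have coordinates in $D^{-1}\Z$ for some positive integer $D$.

Call a character \emph{exceptional} if, for some pants decomposition of $\Sigma$, an interior curve has trace $\pm2$ or the restriction to a pair of pants is reducible. Whang \cite{Wh} showed that, except on the Cayley cubic, these are exactly the points on $\A^1$-curves. For $D=1$ he proved that the other integer points form finitely many mapping class group orbits. That finiteness already fails for $D=2$, by Remark \ref{rem:sharp} below.

\begin{thm}\label{thm:char}
For every $D\geq1$ there is $C$ such that, for $R\geq3$, the set $X_{\mathbf k}(D,R)$ has at most $\exp(C\sqrt{\log R})$ unexceptional points. For each $\epsilon>0$ it has $O(R^\epsilon)$ points outside a suitable Zariski closed set of exceptional characters.
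\end{thm}

The use of systolic geometry and of the fibration by pants traces follows \cite{Wh}. The new input is a pants decomposition that is short in two metrics at once (Proposition \ref{prop:bers}).

\subsection{Organization}

The counting theorems are deduced first, and the two descent statements on which they rest are proved last. Section \ref{sec:moves} sets up the moves and states Proposition \ref{prop:descent}. Section \ref{sec:count} derives Theorem \ref{thm:main} and Corollary \ref{cor:cubic} from it. Section \ref{sec:char} derives Theorem \ref{thm:char} from Proposition \ref{prop:bers}. Section \ref{sec:lower} proves Theorems \ref{thm:lower} and \ref{thm:ff}. Section \ref{sec:proofs} proves the two propositions.

\subsection{Notation}

The letter $C$ denotes a positive constant that may change from line to line. In the proof of Theorem \ref{thm:main} it depends only on $n$. Elsewhere, $C$ and the implied constants may depend on the fixed variety, on $D$ and on $U$. They never depend on $R$, $h$, $T$ or $s$. A \emph{central conic} is a smooth, geometrically irreducible affine plane conic whose quadratic part is nondegenerate.

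\section{Moves with denominators}\label{sec:moves}

\subsection{The moves and the exceptional set}

For each $j$, write $Q=a_jx_j^2+L_jx_j+Q_j$, where $L_j$ and $Q_j$ do not involve $x_j$. If $a_j\neq0$, the \emph{move} $m_j$ replaces $x_j$ by
\begin{equation}\label{eq:move}
x_j'=\frac1{a_j}\Big(a\prod_{i\neq j}x_i-L_j\Big)-x_j
\end{equation}
and fixes the other coordinates. It is a polynomial involution of $V$ defined over $\Q$, and $a_jx_jx_j'=Q_j$ on $V$. Let $D_0\leq H^n$ be the product of the nonzero $|a_j|$.

Given $y\in V$ and two indices $i\neq j$, we obtain a \emph{plane section} of $V$ through $y$ by freezing all coordinates except $x_i$ and $x_j$. Its equation has degree at most two.

\begin{defn}\label{def:E}
A point $y\in V$ is \emph{degenerate} if one of its plane sections is not a central conic, or if $n\geq4$ and a coordinate of $y$ is zero. Let $\E_T$ be the set of points carried to a degenerate point by at most $T$ moves. Put $\E=\bigcup_T\E_T$.
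\end{defn}

Degeneracy is the vanishing of a discriminant or a coordinate, so each $\E_T$ is Zariski closed. It is nowhere dense unless a component of $V$ consists of degenerate points.

Every exceptional point lies on an $\A^1$-curve. Indeed, a plane section that is not a central conic is a parabola or a union of complex lines. If $n\geq4$, then $V\cap\{x_i=0\}$ is cut out by a polynomial of degree at most two in at least three variables, so it too is a union of complex lines. Finally, moves carry $\A^1$-curves to $\A^1$-curves.

\subsection{Truncated descent}

For $R\geq3$ and $T\geq1$, put
\[
L=T\log H+\frac{\log R}{T},\qquad M=D_0^{\lfloor nT\rfloor}.
\]
Note that $M\leq e^{CL}$.

\begin{prop}\label{prop:descent}
Every $x\in V(\Z)\cap B(R)$ is carried by at most $T$ moves to a point $y\in V(\Q)$ with the following properties.
\begin{enumerate}
\item We have $y\in B(R)$ and $My\in\Z^n$.
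\item Either $n-2$ coordinates of $y$ have absolute value at most $e^{CL}$, or $n\geq4$ and a coordinate of $y$ is zero.
\end{enumerate}
\end{prop}

We call points with these two properties \emph{reduced}.

\section{Converting the descent to a count}\label{sec:count}

We need only a crude bound for integer points on conics.

\begin{lem}\label{lem:conic}
Let $P,Y\geq3$. A central conic with integer coefficients of size at most $P$ has at most $P^C\log Y$ integer points in $[-Y,Y]^2$, where $C$ is absolute.
\end{lem}

\begin{proof}
Completing squares maps these points injectively to integer solutions of $u^2-\Delta v^2=N$, where $1\leq|\Delta|,|N|\leq P^C$ and $|u|,|v|\leq P^CY$. Divide the solutions into at most $N^2$ classes modulo $N$. For two solutions in one class, the quotient
\[
\frac{u+v\sqrt\Delta}{u'+v'\sqrt\Delta}=\frac{uu'-\Delta vv'}{N}+\frac{u'v-uv'}{N}\sqrt\Delta
\]
has integer coordinates of size at most $P^CY^2$, and norm one. Here $\sqrt\Delta$ is a formal symbol if $\Delta$ is a square. The norm one elements either number at most four, or are the $\pm\eta^j$ for a real number $\eta>2$. So each class has $O(\log(PY))$ members.
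\end{proof}

\begin{lem}\label{lem:reduced}
At most $e^{CL}\log R$ points of $V$ are carried to a nondegenerate reduced point by at most $T$ moves.
\end{lem}

\begin{proof}
There are at most $n^{T+1}\leq e^{CL}$ sequences of moves, so it suffices to count the nondegenerate reduced points $y$. Each has $n-2$ coordinates in $M^{-1}\Z\cap[-e^{CL},e^{CL}]$. There are at most $e^{CL}$ choices for their positions and values.

Fix a choice, and let $y_i,y_j$ be the other two coordinates. Multiplying \eqref{eq:main} by $M^n$ shows that $(My_i,My_j)$ is an integer point of size at most $MR$ on a central conic with integer coefficients of size at most $e^{CL}$. Now apply Lemma \ref{lem:conic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} given Proposition \ref{prop:descent}]
The proposition and Lemma \ref{lem:reduced} give
\[
|(V(\Z)-\E_T)\cap B(R)|\leq\exp\Big(CT\log H+\frac{C\log R}{T}\Big)\log R .
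\]
For the first assertion take $T=\sqrt{\log R/\log H}$. For the second, fix $T\geq\max(1,2C/\epsilon)$ and let $Z=\E_T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cubic}]
Scale the three linear forms to have integer coefficients, and use them as coordinates. After clearing denominators, this identifies $U$ over $\Q$ with a surface $V$ as in \eqref{eq:main}. It sends $U(\Z)$ into $V(\Z)$ and changes sizes by a bounded factor.

Let $x\in U(\Z)\cap B(R)$ lie on no $\A^1$-curve over $\Z$. Let $y$ be the reduced point obtained from $x$ with $T=\sqrt{\log R}$. Lemma \ref{lem:reduced} bounds the number of $x$ for which $y$ is nondegenerate.

Suppose that a plane section through $y$ is not a central conic. Then either $y$ lies on a line or parabola defined over $\Q$, or the section consists of two distinct lines crossing at $y$. In the first case $x=\gamma(0)$ for a nonconstant polynomial map $\gamma:\A^1\to U$ over $\Q$. Rescaling the parameter makes its coefficients integers, which is a contradiction. In the second case $y$ is the unique singular point of a fiber of a coordinate function. Since $V$ is smooth, only finitely many fibers are singular. This case therefore contributes $O(3^T)$ points.
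\end{proof}

\section{The count on character varieties}\label{sec:char}

Fix a hyperbolic metric $\sigma$ on $\Sigma$ with geodesic boundary. The group $\SL_2(\C)$ acts on hyperbolic space $\HH^3$, and the translation length of a matrix $A$ is $2\log(1+|\tr A|)+O(1)$. The following statement takes the place of Proposition \ref{prop:descent}.

\begin{prop}\label{prop:bers}
Let $1\leq T\leq\sqrt h$. Let $\rho:\pi_1\Sigma\to\SL_2(\C)$ have boundary traces $\mathbf k$, and suppose that each $\rho(g_i)$ moves a point $o\in\HH^3$ by at most $h$. Then $\Sigma$ has a pants decomposition whose curves have $\sigma$-length $O(T)$ and whose images under $\rho$ have translation length $O(h/T)$.
\end{prop}

\subsection{Standard facts}

We use the following results.

\smallskip
(a) The trace of a word of length $l$ in the $g_i^{\pm1}$ is an integer polynomial of degree at most $l$ in our coordinates. This follows from the reduction by trace identities in \cite{Ho}, in which no step increases the total word length.

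(b) For a finite set of isometries of $\HH^3$, let $\ell$ be the largest translation length of a product of at most two of them. Then there is a point that each of them moves by at most $\ell+O(1)$ \cite{BF}.

(c) Let $Y$ be a one-holed torus or a four-holed sphere. Take three essential simple closed curves that meet pairwise once in the first case, and pairwise twice in the second. A character of $Y$ is determined by its boundary traces and the traces $x,y,z$ of these curves. They satisfy the Fricke relation
\[
x^2+y^2+z^2\pm xyz=c_1x+c_2y+c_3z+c_0,
\]
where the $c_i$ are fixed integer polynomials in the boundary traces. Cut $Y$ along the first curve. If $x\neq\pm2$ and the character is irreducible on each resulting pair of pants, then the relation defines a central conic in $(y,z)$. For the sphere see \cite{BG}. For the torus with boundary trace $k$, the conic is $y^2+z^2-xyz=k+2-x^2$, and irreducibility implies that the right side is nonzero.

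\subsection{Proof of Theorem \ref{thm:char} given Proposition \ref{prop:bers}}

Let $\chi\in X_{\mathbf k}(D,R)$ be the character of $\rho$. By (a) and (b), Proposition \ref{prop:bers} applies with $h=C\log R$. Fix $T\in[1,\sqrt h]$, and let $\alpha_1,\ldots,\alpha_d$ be the resulting interior curves, realized as $\sigma$-geodesics. We count the $\chi$ for which every $\chi(\alpha_i)\neq\pm2$ and the restriction to every pair of pants is irreducible.

\emph{Dual curves.} Cut $\Sigma$ along all $\alpha_j$ with $j\neq i$, and let $Y_i$ be the piece containing $\alpha_i$. Every point of a pair of pants is within $O(1)$ of its boundary, and that boundary has length $O(T)$. So each pair of pants has diameter $O(T)$, and its boundary components are joined in pairs by simple arcs of length $O(T)$.

If $Y_i$ is a torus, close up such an arc along $\alpha_i$ to get a curve $\beta_i$ meeting $\alpha_i$ once. If $Y_i$ is a sphere, use two such arcs and a piece of $\alpha_i$ to join two boundary components on opposite sides of $\alpha_i$. Let $\beta_i$ bound a thin neighborhood of this path and those two components. In both cases, resolving the crossings of $\alpha_i\cup\beta_i$ gives a third curve $\gamma_i$ as in (c).

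All these curves have $\sigma$-length $O(T)$, and hence are represented by words of length $O(T)$. There are thus at most $e^{CT}$ possibilities for the system $(\alpha_i,\beta_i,\gamma_i)_{i\leq d}$. Fix one of them.

\emph{Traces.} By (a), the traces of these curves have a common denominator $D^{O(T)}$ and size at most $e^{CTh}$. The traces $\chi(\alpha_i)$ have size at most $e^{Ch/T}$. So they can be chosen in at most $e^{C(T+h/T)}$ ways. Once they are fixed, (c) and Lemma \ref{lem:conic} leave at most $e^{C(T+h/T)}Th$ choices for each pair $(\chi(\beta_i),\chi(\gamma_i))$.

\emph{Gluing.} Suppose that two $\SL_2$ local systems give the same values for all these traces. Their restrictions to each $Y_i$ are irreducible with the same character, so they are isomorphic. Choose an isomorphism on each pair of pants. By irreducibility it is unique up to sign, so the chosen isomorphisms match up to sign across every $\alpha_i$. The two local systems therefore differ by a twist in $H^1(\Sigma,\{\pm1\})$. This leaves $O(1)$ possibilities for $\chi$.

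In total we have counted at most $e^{C(T+h/T)}h^C$ characters, and they include all unexceptional ones. Taking $T=\sqrt h$ proves the first assertion. For the second, take $T$ to be a large constant. Only finitely many pants decompositions then occur, so the characters not counted lie in a fixed Zariski closed set of exceptional characters. \qed

\section{Lower bounds}\label{sec:lower}

\subsection{Units from divisors}

We use quadratic orders of generalized Shanks type, whose units are explicit. See \cite{PPW} for these families and their history. The next lemma is valid over $\Z$ with $m\geq2$, and over $\F_q[t]$ with $m=t$ and $|f|=q^{\deg f}$.

\begin{lem}\label{lem:unit}
Suppose that $s\geq1$ and $bb'=1+m^s$. Put $x=mb+b'$, and adjoin to the base ring an element $\omega$ with $\omega^2-x\omega+m=0$. The resulting ring has an element $\varepsilon$ of norm $-1$ whose coordinates in the basis $1,\omega$ have size at most $C^{s^2}$.
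\end{lem}

\begin{proof}
Let $\bar\omega=x-\omega$ and $\xi=1-b\omega$. Then $\xi\bar\xi=1-bx+mb^2=-m^s$. Put
\[
S=\sum_{i=0}^{s-1}(b\bar\omega)^i,\qquad\varepsilon=b^s\xi-\omega^sS .
\]
Since $\omega\bar\omega=m$ and $\bar\xi S=1-(b\bar\omega)^s$, we have
\[
\bar\omega^s\varepsilon=(b\bar\omega)^s\xi+\xi\bar\xi S=\xi .
\]
Taking norms gives $\varepsilon\bar\varepsilon=-1$. The size bound follows from $|b|,|x|\leq C^s$.
\end{proof}

Let $k'\in\{0,(m-1)^2\}$. Put $\theta=x$ in the first case and $\theta=1+\omega^2$ in the second, so that $\theta$ has norm $x^2+k'$. For odd $j\geq1$, define $y$ and $z$ by
\begin{equation}\label{eq:points}
y-z\omega=\theta\varepsilon^j .
\end{equation}
Taking norms gives
\begin{equation}\label{eq:slice}
x^2+y^2+mz^2+k'=xyz .
\end{equation}
For fixed $s$, each value of $x$ comes from at most two divisors $b$, because $mb^2-xb+1+m^s=0$.

\subsection{Proof of Theorem \ref{thm:lower}}

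A real solution of \eqref{eq:example} other than the origin has no zero coordinate. Each of its plane sections has the form $a_iX^2+a_jY^2-pXY+c=0$ with $a_i,a_j,c>0$. The section has a real point, so $p^2>4a_ia_j$, and it is a central conic. The moves fix the origin. Hence no other real point is exceptional, and Theorem \ref{thm:main} gives the upper bound.

Let $V_0\subset V$ be the surface $x_3=\cdots=x_{n-1}=1$, so that $V_0=V$ when $n=3$. It is the surface \eqref{eq:slice} with $k'=k+n-3$. The variety $V$ is irreducible: its equation is monic and quadratic in $x_1$, and the discriminant is not a square, since its leading coefficient in $x_2$ is $(x_3\cdots x_n)^2-4$. The same argument applies to $V_0$.

Let $G$ be the group generated by $m_1,\ldots,m_{n-1}$. It preserves $V(\Z)$. We claim that the Zariski closure $W$ of $GV_0$ is $V$. On the $(1,j)$ plane section through a positive real point, where $1<j<n$, the map $m_1m_j$ is linear with determinant one and trace greater than two. The point therefore has an infinite orbit. So if $W$ contains the point, it contains the whole section.

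Choose a positive real point of $V_0$ at which $x_1$ is a simple root of \eqref{eq:example}. Near it, $x_2,\ldots,x_n$ are coordinates on $V(\R)$. Varying $x_3,\ldots,x_{n-1}$ in turn shows that $W$ contains a neighborhood of this point in $V(\R)$. This proves the claim.

We can now fix $g\in G$ such that $V_0-g^{-1}U$ has dimension at most one. There is $J$ such that this set meets the conic over each large integer $x$ in at most $J$ points.

Let $s$ be large and let $b$ be a positive divisor of $1+m^s$. Then $x\geq m^{s/2}$, so $x^2-4m$ is a positive nonsquare and $\varepsilon$ has infinite order. The points \eqref{eq:points} with $j=1,3,\ldots,2J+1$ are thus distinct, and $g$ maps at least one of them into $U$. Writing $\tau$ for the divisor function, we obtain
\[
|U\cap\Z^n\cap B(C^{s^2})|\geq\tfrac12\tau(1+m^s).
\]

Take $s$ to be the product of the first $r$ odd primes. For each $e\mid s$, the number $1+m^e$ divides $1+m^s$. By Zsigmondy's theorem \cite{Zs}, unless $(m,e)=(2,3)$ it has a prime factor dividing no $1+m^{e'}$ with $1\leq e'<e$. Hence $\tau(1+m^s)\geq2^{2^r-1}$.

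Choose $r$ maximal subject to $C^{s^2}\leq R$. Since $\log s\sim r\log r$, we have
\[
r\sim\frac{\log\log R}{2\log\log\log R}.
\]
The lower bound follows because $\frac12\log2>\frac13$. \qed

\begin{rem}\label{rem:sharp}
The square root in the descent is optimal over $\Z$. Take $k'=0$ and $b=j=1$ in \eqref{eq:points}. The resulting point has size at most $C^{s^2}$. Its coordinates generate the ideal of $\Z[1/m]$ generated by $x=m^s+m+1$, and the moves preserve this ideal. So every coordinate of every point in its orbit has numerator at least $m^s$ in absolute value.

In particular, different $s$ give different orbits. When $m=4$, the points $(x/2,y/2,z)$ are characters of the one-holed torus with boundary trace $-2$ and denominator $D=2$.
\end{rem}

\subsection{Proof of Theorem \ref{thm:ff}}

The proofs of Proposition \ref{prop:descent} and Lemmas \ref{lem:conic} and \ref{lem:reduced} use only the following properties of $\Z$ and its absolute value.
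\begin{itemize}
\item Nonzero elements have size at least one, and $2\neq0$.
\item There are $O(Y)$ elements of size at most $Y$ for $Y\geq1$, and $|N|$ residue classes modulo $N$.
\item Uniformly in $\Delta\neq0$, the equation $u^2-\Delta v^2=1$ has $O(\log Y)$ solutions of size at most $Y$ for $Y\geq3$.
\end{itemize}
All of these hold in $\F_q[t]$, with constants depending on $q$. For the last one, either there are at most $q+1$ solutions, or they are the $\pm\eta^j$ for a solution $\eta$ of positive degree.

On our surface, the section $x=c$ is $y^2-cyz+tz^2+c^2=0$. For $c\in\F_q(t)$ it is a central conic unless $c=0$, in which case its only rational point is the origin. The sections $y=c$ behave in the same way. The section $z=c$ is a central conic unless $c\in\{0,\pm2\}$. As neither $-1$ nor $-t$ is a square in $\F_q(t)$, the origin is the only rational point on these three sections. So the origin is the only exceptional rational point, and the upper bound follows.

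For the lower bound, let $s=(q^r-1)/2$. The roots of $1+t^s$ are the $s$ nonsquares in $\F_{q^r}$. It therefore has at least $s/r$ distinct irreducible factors, and at least $2^{s/r}$ monic divisors. By \eqref{eq:points} we obtain at least $2^{s/r-1}$ solutions of degree at most $Cs^2$. Choose $r$ maximal with $Cs^2\leq h$. Then $s\gg\sqrt h$ and $r\ll\log h$. \qed

\section{Proofs of the descent statements}\label{sec:proofs}

\subsection{One step of the descent}

Put $\kappa=2n^2H$. This bounds the sum of the absolute values of the coefficients of $Q$. For $x\in\R^n$, let $\alpha(x)$ be the product of the $n-2$ smallest of the numbers $|x_i|$.

\begin{lem}\label{lem:step}
Let $x\in V(\R)$ satisfy $\alpha(x)\geq2\kappa^2$. Then $|x_j|$ is maximal for a unique index $j$. For this index, $a_j\neq0$ and
\[
|x_j'|<\max_{i\neq j}|x_i| .
\]
Moreover, the numbers $u_i=\log(|x_i|/\kappa)$ satisfy $u_j\geq\sum_{i\neq j}u_i$.
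\end{lem}

\begin{proof}
Relabel so that $|x_1|\leq\cdots\leq|x_n|$, and write $\alpha=\alpha(x)$. Then $|x_{n-2}|\geq1$, and
\begin{equation}\label{eq:top}
\alpha|x_{n-1}x_n|\leq|Q(x)|\leq\kappa|x_n|^2 .
\end{equation}
Thus $|x_n|\geq\alpha|x_{n-1}|/\kappa>|x_{n-1}|$. If $a_n=0$, then $|Q(x)|\leq\kappa|x_{n-1}x_n|$, which would force $\alpha\leq\kappa$. So $a_n\neq0$, and
\[
|x_n'|=\frac{|Q_n(x)|}{|a_nx_n|}\leq\frac{\kappa|x_{n-1}|^2}{|x_n|}\leq\frac{\kappa^2}{\alpha}|x_{n-1}|<|x_{n-1}| .
\]
Finally, \eqref{eq:top} gives $\kappa|x_n|\geq\prod_{i<n}|x_i|$. That is, $u_n\geq\sum_{i<n}u_i+(n-3)\log\kappa$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:descent}}

Put $x^{(0)}=x$. As long as $\alpha(x^{(t-1)})\geq2\kappa^2$, let $j_t$ be the index given by Lemma \ref{lem:step}, and put $x^{(t)}=m_{j_t}x^{(t-1)}$. By that lemma, all these points lie in $B(R)$, and $j_{t+1}\neq j_t$.

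\subsubsection*{Denominators}

Put $\delta^{(0)}=(1,\ldots,1)$. Obtain $\delta^{(t)}$ from $\delta^{(t-1)}$ by replacing entry $j_t$ with the sum of the other entries. Call the new entry $d_t$, and put $d_0=1$. Since consecutive indices differ, induction shows that $d_t$ is the largest entry of $\delta^{(t)}$ and that
\begin{equation}\label{eq:dt}
d_{t-1}+1\leq d_t\leq nd_{t-1}.
\end{equation}
We claim that
\begin{equation}\label{eq:den}
D_0^{\delta_i^{(t)}-1}x_i^{(t)}\in\Z\qquad(1\leq i\leq n).
\end{equation}
This is clear for $t=0$. Assume it at time $t-1$. The first term on the right of \eqref{eq:move} is then made integral by $D_0$ to the power
\[
1+\sum_{i\neq j_t}\big(\delta_i^{(t-1)}-1\big)=d_t-(n-2)\leq d_t-1 .
\]
The second term is made integral by $D_0^{d_{t-1}-1}$. This proves the claim.

\subsubsection*{A monotone pairing}

Whenever $j_{t+1}$ is defined, no coordinate of $x^{(t)}$ is zero. We may then put $u_i^{(t)}=\log(|x_i^{(t)}|/\kappa)$ and
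\[
\Phi_t=\sum_{\substack{i,k\neq j_{t+1}\\ i\neq k}}u_i^{(t)}\delta_k^{(t)} .
\]
The $u_i^{(t)}$ may be negative. Clearly $\Phi_0\leq n^2\log R$.

Suppose that $t\geq1$ and that $\Phi_t$ is defined. Write $p=j_t$ and $r=j_{t+1}$, and let $I$ be the set of the other $n-2$ indices. The sum $\Phi_{t-1}$ omits the only index that changes at step $t$. So both $\Phi_{t-1}$ and $\Phi_t$ can be computed from $u=u^{(t)}$ and $\delta=\delta^{(t)}$.

Put $u_I=\sum_{i\in I}u_i$ and $\delta_I=\sum_{i\in I}\delta_i$. Then $\delta_p=\delta_r+\delta_I$. The terms with both indices in $I$ cancel in the difference, and we find
\[
\Phi_{t-1}-\Phi_t=(u_I\delta_r+u_r\delta_I)-(u_I\delta_p+u_p\delta_I)=\delta_I(u_r-u_p-u_I).
\]
This is nonnegative by Lemma \ref{lem:step}. Hence
\begin{equation}\label{eq:Phi}
\Phi_t\leq n^2\log R
\end{equation}
whenever $\Phi_t$ is defined.

\subsubsection*{Stopping}

Let $t$ be the first time at which $\alpha(x^{(t)})<2\kappa^2$ or $d_t>T$, and put $y=x^{(t)}$. By \eqref{eq:dt} we have $t\leq T$ and $d_t\leq nT$. So \eqref{eq:den} gives $My\in\Z^n$, which is the first required property. In particular, every nonzero coordinate of $y$ has absolute value at least $M^{-1}$.

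Suppose first that $\alpha(y)<2\kappa^2$. For $n=3$ this bounds the smallest coordinate. For $n\geq4$, either a coordinate is zero, or each of the $n-2$ smallest coordinates has absolute value at most $2\kappa^2M^{n-3}\leq e^{CL}$.

Otherwise $t\geq1$, $d_t>T$, and $\Phi_t$ is defined. We have $u_i^{(t)}\geq-\log(\kappa M)\geq-CT\log H$ and $1\leq\delta_k^{(t)}\leq nT$. So every term of $\Phi_t$ is at least $-CT^2\log H$. By \eqref{eq:Phi}, every term is therefore at most
\[
n^2\log R+CT^2\log H\leq CTL .
\]
For each of the $n-2$ indices $i\notin\{j_t,j_{t+1}\}$, one of these terms is $u_i^{(t)}d_t$. Since $d_t>T$, it follows that $u_i^{(t)}\leq CL$, and hence $|y_i|\leq e^{CL}$. \qed

\subsection{Proof of Proposition \ref{prop:bers}}

Fix a smooth triangulation of $\Sigma$. We construct a $\rho$-equivariant map $f$ from the universal cover of $\Sigma$ to $\HH^3$.

Send a fixed lift of each interior vertex to $o$. For each boundary component, fix a lift, with stabilizer $\langle c\rangle$. Send a fixed set of representatives of its vertices modulo $\langle c\rangle$ to the midpoint of $[o,\rho(c)o]$. Since triangles in $\HH^3$ are uniformly thin, $\rho(c)$ moves this midpoint by at most its translation length plus $O(1)$. As $\mathbf k$ is fixed, this is $O(1)$.

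Extend $f$ equivariantly to all vertices, then to edges by geodesics of constant speed, and then to triangles by geodesic coning from a vertex. All edges have images of length $O(h)$, and boundary edges have images of length $O(1)$. By convexity of distance in $\HH^3$, the map $f$ is $O(h)$-Lipschitz. Each triangle is mapped onto a geodesic triangle, with area at most $\pi$.

Let $\sigma_f$ be the pullback of the hyperbolic metric under $f$. It descends to a nonnegative quadratic form on $\Sigma$ that is smooth away from the edges. Its eigenvalues $\mu_1,\mu_2$ relative to $\sigma$ satisfy
\[
\mu_1,\mu_2\ll h^2,\qquad\int_\Sigma\sqrt{\mu_1\mu_2}\;d\mathrm{area}_\sigma\ll1 .
\]
Put $\lambda=h/T^2$, so that $1\leq\lambda\leq h$, and consider the metric $\sigma'=\lambda^2\sigma+\sigma_f$. Its area is at most
\[
\int_\Sigma(\lambda+\sqrt{\mu_1})(\lambda+\sqrt{\mu_2})\;d\mathrm{area}_\sigma\ll\lambda^2+\lambda h+1\ll\lambda h .
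\]
Its boundary has length $O(\lambda)$.

Attach to each boundary component a flat cylinder of length $Kh$, where $K\geq1$ is a constant to be chosen. The total area is $O(K\lambda h)$. Replace the metric by a smooth one that dominates it. By changing it only in a thin neighborhood of the finite graph along which it is not smooth, we can do this while adding at most one to the area. Finally, cap each cylinder with a once-punctured disc. This gives a Riemann surface of genus $g$ with $b$ punctures.

By Bers' theorem \cite[Chapter 5]{Bu}, that surface has a pants decomposition whose hyperbolic lengths are bounded in terms of $g$ and $b$. By Maskit's inequality \cite{Ma}, a simple closed geodesic of length $\ell$ has extremal length at most $\frac12\ell e^{\ell/2}$. So these curves have extremal length $O(1)$.

Apply the definition of extremal length to the conformal metric that is zero on the caps and equals our metric elsewhere. Each curve then has a representative of length $O(\sqrt{K\lambda h})$. This representative is essential and nonperipheral, so it meets $\Sigma$. Since $\lambda\leq h$, its length is less than $Kh$ when $K$ is large enough, and so it cannot reach a cap.

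Retracting the cylinders gives a freely homotopic curve in $\Sigma$ of $\sigma'$-length $O(\sqrt{\lambda h})=O(h/T)$. As $\sigma'\geq\sigma_f$, its image under $\rho$ has translation length $O(h/T)$. As $\sigma'\geq\lambda^2\sigma$, its $\sigma$-length is $O(h/(T\lambda))=O(T)$. \qed

\end{document}
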